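# Bounded geodesics along submanifolds of directions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a finite-volume locally symmetric space of noncompact type, of any rank. We prove that in a real-analytic family of geodesic rays, of any dimension, the bounded rays form a hyperplane absolute winning set, provided that no open subfamily lifts into a single horoball. For the family of all rays from a point this recovers theorems of Guan–Wu and Wu. We also obtain winning results on analytic manifolds of matrices and on smooth nondegenerate manifolds of vectors, and we prove the second conjecture of Guan and Wu.

## 1. Introduction

Let $X$ be a symmetric space of noncompact type, $G$ the identity component of its isometry group, $\Gamma\subset G$ a lattice, and $M=\Gamma\backslash X$. Up to finite covers, these are all the finite-volume locally symmetric spaces of noncompact type. A ray in $X$ is *bounded* if its image in $M$ is relatively compact.

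We write HAW for hyperplane absolute winning (see §2). HAW sets have full Hausdorff dimension in every open set, and the class is stable under countable intersections and $C^1$ diffeomorphisms [BFKRW, KW].

### Previous results

Guan and Wu [GW] proved that the directions of bounded rays from any point $o$ form a HAW subset of the unit sphere $S_oX$ when $\Gamma$ is commensurable with $\mathrm{SL}_3(\mathbb Z)$. They conjectured this for every $M$. Wu [W2] has proved that conjecture, together with the analogous statement for a diagonalizable flow on a whole expanding horospherical subgroup. He also proved that weighted badly approximable matrices are HAW in the space of all matrices [W1].

These theorems say nothing about a curve of directions, because a HAW set can miss any given submanifold of positive codimension. On submanifolds, winning was known in special settings:

- curves of directions in rank one, by Aravinda and Leuzinger [AL];
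- certain curves in products of copies of $\mathrm{SL}_2$ [EGL], and other special classes of curves [Kh];
- weighted badly approximable vectors on $C^2$ nondegenerate planar curves [ABV], on analytic nondegenerate curves [BNY2], and on analytic nondegenerate manifolds and Diophantine affine subspaces [DS].

### New results

An *analytic family of rays* is a family $(c_x)_{x\in N}$ of unit-speed geodesic rays in $X$, where $N$ is a real-analytic manifold of positive dimension and $x\mapsto\dot c_x(0)$ is analytic. We call it *free* if there is no nonempty open $U\subset N$ such that the rays $c_x$, $x\in U$, all lie in one horoball.

**Theorem A.** *For every free analytic family of rays in $X$ and every lattice $\Gamma$, the set $\{x\in N: c_x\text{ is bounded}\}$ is HAW on $N$.*

The hypothesis does not involve $\Gamma$. The starting point and the position of the direction in the Weyl chamber may vary, and the rays may be singular.

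Freeness says that no open subfamily has its endpoints in a closed Tits ball of radius $\pi/2$. This radius cannot be lowered. Indeed, in a product of two finite-area hyperbolic surfaces take $c_x(t)=(\gamma_x(t\sin\vartheta),\gamma(t\cos\vartheta))$, where $\gamma_x$ runs through the rays from a point, $\gamma$ goes out a cusp, and $0<\vartheta<\pi/2$. No $c_x$ is bounded. Yet the endpoints are at mutual Tits distance $2\vartheta$, so no two lie in a ball of radius less than $\vartheta$.

**Corollary B.** *Let $N\subset S_oX$ be a connected analytic submanifold, for example a curve, not contained in a proper algebraic subset of the sphere. Then the bounded directions are HAW on $N$.*

The case $N=S_oX$ is the geodesic theorem of [GW] and [W2].

For positive weights $\mathbf r\in\mathbb R^a$ and $\mathbf s\in\mathbb R^m$, each with sum $1$, put
$$g_t=\operatorname{diag}(e^{r_1t},\dots,e^{r_at},e^{-s_1t},\dots,e^{-s_mt}),\qquad u_F=\begin{pmatrix}I_a&F\\0&I_m\end{pmatrix}.$$
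A matrix $F$ lies in the set $\mathbf{Bad}(\mathbf r;\mathbf s)$ of weighted badly approximable matrices exactly when $\{g_tu_F\mathbb Z^{a+m}\}_{t\ge0}$ is bounded [Kl]. For vectors, $\mathbf{Bad}(\mathbf w)=\mathbf{Bad}(1;\mathbf w)$.

**Corollary C.** *Let $N$ be a connected analytic manifold.*

1. *Let $\psi:N\to\mathrm{SL}_d(\mathbb R)$ be analytic and let $g_t$ be any diagonal one-parameter subgroup. Suppose that for each nonzero decomposable $v\in\bigwedge^k\mathbb R^d$, $0<k<d$, there is an $x$ with $\|g_t\psi(x)v\|\to\infty$. Then for every unimodular lattice $\Lambda$, the set of $x$ with $\{g_t\psi(x)\Lambda\}_{t\geq0}$ bounded is HAW.*
2. *Let $F:N\to\mathrm{Mat}_{a\times m}(\mathbb R)$ be analytic, and suppose that $1$ and the minors of $F$ of all orders are linearly independent functions. Then $F^{-1}(\mathbf{Bad}(\mathbf r;\mathbf s))$ is HAW for all positive weights.*

The next result removes analyticity from the theorems of [BNY2, DS] on nondegenerate manifolds. Without analyticity, full dimension is due to L. Yang [Y1], and winning is raised as an open direction in [Z, §4]. We treat $C^\infty$ maps and do not seek the minimal smoothness.

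**Theorem D.** *Let $U\subset\mathbb R^n$ be open and let $f:U\to\mathbb R^m$ be $C^\infty$. Suppose that at every point the partial derivatives of $f$ of positive order span $\mathbb R^m$. Then $f^{-1}(\mathbf{Bad}(\mathbf w))$ is HAW for every positive weight $\mathbf w$.*

Finally, we prove [GW, Conjecture 1.6], which is established there for $\mathrm{SL}_3(\mathbb R)/\mathrm{SL}_3(\mathbb Z)$.

**Theorem E.** *Let $L$ be any Lie group, $\Delta\subset L$ a lattice and $y\in L/\Delta$. The unit vectors $Z\in\operatorname{Lie}L$ for which $\{e^{tZ}y\}_{t\ge0}$ is bounded form a HAW subset of the unit sphere.*

### Method

As in [BNY1, BNY2, W1, W2], we combine nondivergence with an induction over scales. Those proofs use the special form of the available unipotent directions. For example, [W2] uses a highest root vector, which need not be tangent to a given submanifold.

Our replacement is Lemma 7, which works for an arbitrary tangent direction. It propagates to smaller scales the statement that a rational vector which stays small on a ball is almost invariant. This is close in spirit to the avoidance principle of [LMMS]. Lemma 6, a gap principle, starts the induction with no Diophantine hypothesis. Other borrowed ideas are credited where they occur.

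## 2. The game

The hyperplane absolute game on an open set $U\subset\mathbb R^n$ starts with Bob choosing $\beta\in(0,1/3)$ and a closed ball in $U$. In each round, if the current ball has radius $\rho$, Alice deletes from it the $\beta\rho$-neighbourhood of an affine hyperplane. Bob then chooses a closed ball of radius at least $\beta\rho$ in what remains. A set is HAW on $U$ if Alice can force the intersection of the balls to meet it. On manifolds one uses charts.

A *central cut*, along a hyperplane through the centre, at least halves the radius. By alternating central cuts with her strategy for $\beta^2$, Alice can always make the radii tend to $0$. In particular, being HAW is a local property.

Call a set *thin* if it lies in a countable union of $C^1$ hypersurfaces. The zeros of finite order of a smooth function form a thin set, since at each of them some derivative vanishes and has nonzero gradient.

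**Lemma 1.** *If every point outside a thin set has a neighbourhood on which $S$ is HAW, then $S$ is HAW.*

*Proof.* The complement of a thin set is HAW, by locality, diffeomorphism invariance and countable intersection. Alice plays for this complement until the current ball lies in one of the given neighbourhoods. Then she plays for $S$. ∎

For a map $P$ into a Euclidean space, write $\|P\|_B=\sup_B\|P\|$. Let $P$ be polynomial of degree at most $D$, and let $B'\subset B$ be balls of radii $\rho',\rho$. Equivalence of norms on polynomials gives
$$\|P\|_{B'}\gg(\rho'/\rho)^D\|P\|_B,\qquad \|dP\|_B\ll\rho^{-1}\|P\|_B.\tag{1}$$

We group the rounds into *stages* of $J$ rounds, each stage containing a central cut. Let $B_m$ be the ball at the start of stage $m$, let $\rho_m$ be its radius, and let $x_\infty$ be the limit point. Then $\beta^J\rho_m\le\rho_{m+1}\le\rho_m/2$, so for some $\kappa\in(0,1)$,
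$$\|P\|_{B_{m+1}}\ge\kappa\|P\|_{B_m}.\tag{2}$$

A *request* at stage $m$ is a pair $(P,l)$, where $P$ is a polynomial map of degree at most $D$ and $l>0$. It is *honoured* if $\|P(x_\infty)\|\ge e^{-l}\|P\|_{B_m}$. The next lemma combines ideas from [FKMS] and [FSU, Appendix C].

**Lemma 2.** *Given $n,D,\beta$, there are $J$, $\theta>0$ and a strategy for Alice, using only the moves and requests made so far, with the following property. If at each stage finitely many requests are made, with total cost $\sum e^{-\theta l}\le\theta$, then all requests are honoured.*

*Proof.* Replacing $P$ by $\|P\|^2$ and $D$ by $2D$, we may assume that $P$ is scalar. We ignore $P=0$.

We first show that in a bounded number of rounds Alice can pass from $B$ to a ball on which $|P|\ge2c\|P\|_B$, where $c=c(n,D,\beta)>0$. We induct on the degree. Rescale so that $B$ is the unit ball and $\|P\|_B=1$. If $\|\partial_jP\|_B\le1/(4n)$ for all $j$, then $|P|\ge1/2$ on $B$. Otherwise, by induction, Alice reaches a ball on which some $|\partial_jP|\ge c_1>0$. After a fixed number of central cuts, the radius $\rho$ is small but bounded below. On this ball $P=F+O(\rho^2)$, with $F$ affine and $\|\nabla F\|\ge c_1$. Deleting the neighbourhood of $\{F=0\}$ gives $|P|\ge c_1\beta\rho/2$. This proves the claim, and we pad with central cuts to obtain $J$.

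The unit sphere of $\|\cdot\|_B$ has a $c$-net whose cardinality $Q\ge2$ is independent of $B$. Give a request that has waited $k$ stages the weight $e^{-\theta l}(1+1/Q)^k$. At stage $m$, Alice sorts the waiting requests by a net point nearest to $P/\|P\|_{B_m}$. She applies the claim to the net point of the heaviest class. Every request in that class then satisfies $|P|\ge c\|P\|_{B_m}$ on $B_{m+1}$, and leaves the queue.

The total weight $\Sigma_m$ satisfies $\Sigma_{m+1}\le(1-Q^{-2})\Sigma_m+\theta$. Hence $\Sigma_m\le1$ if $\theta\le Q^{-2}$, and a request $(P,l)$ waits $O(\theta l)$ stages. If it was made at stage $m$, then (2) gives $|P(x_\infty)|\ge ce^{-C\theta l}\|P\|_{B_m}$, with $C$ independent of $\theta$. Since $l\ge\theta^{-1}\log\theta^{-1}$, the request is honoured if $\theta$ is small. ∎

Next comes a game version of the flag argument of Kleinbock and Margulis [KM]. Let $V_{\mathbb Z}$ be a lattice in a vector space $V$. Let $\Psi(x)$ be a linear map from $V$ to a Euclidean space, whose exterior powers are polynomial in $x$ of degree at most $D$. We denote these exterior powers by $\Psi$ too. For a rational subspace $W$, let $v_W$ be the wedge of a basis of $W\cap V_{\mathbb Z}$, with $v_0=1$. Call $W$ *small on $B$* if $\|\Psi v_W\|_B\le1$.

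The *watch on $\Psi$ of level $l$*, started at stage $m$, is the following procedure.

- Choose a subspace $W^*$ maximal among those small on $B_m$, and put $\mathcal F=\{W^*\}$.
- At each later stage, look for a rational subspace $W\supset W^*$, not in $\mathcal F$, which is small on the current ball and makes $\mathcal F\cup\{W\}$ a chain. Add it to $\mathcal F$ and request $(\Psi v_W,l)$. Repeat until there is none.

A watch makes at most $\dim V$ requests.

**Lemma 3.** *If a watch runs forever and its requests are honoured, then $\|\Psi(x_\infty)w\|\ge\kappa e^{-l}$ for all $w\in V_{\mathbb Z}\setminus W^*$.*

*Proof.* Let $W$ be the largest member of the final chain not containing $w$. Then $W'=W+\mathbb Rw$ is comparable with every member. If $W'$ was never added, it was never small, so $\|\Psi(x_\infty)v_{W'}\|\ge1$. If it was added, it was not small at the preceding stage, so $\|\Psi(x_\infty)v_{W'}\|\ge\kappa e^{-l}$. The lemma follows because $v_W\wedge w$ is a nonzero integer multiple of $v_{W'}$ and $\|\Psi(x_\infty)v_W\|\le1$. ∎

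## 3. Expanding families of lattices

Let $H$ be a connected linear semisimple Lie group without compact factors. Let $H_1,\dots,H_r$ be its simple factors, with Lie algebras $\mathfrak h_i$, and let $\mathfrak a\subset\mathfrak h$ be a Cartan subspace. For $x$ near $x_0\in\mathbb R^n$, consider
$$\Phi_t(x)=e^{tA(x)}\varphi(x),\qquad\varphi(x)=e^{Y(x)}.\tag{3}$$
Here $A$ is a $C^\infty$ map into $\mathfrak a$, and $Y$ is a $C^\infty$ map into the sum $\mathfrak u$ of the root spaces with $\alpha(A(x_0))>0$. Decompose $\omega=d\varphi\,\varphi^{-1}$ into root components $\omega_\alpha$. We call $\Phi$ *expanding at $x_0$* if the following hold.

**(H1)** Each $\omega_\alpha$ is nonzero at $x_0$ or vanishes identically near $x_0$.

**(H2)** For every non-fixed vector $v$ in a finite-dimensional representation of $H$, there is a weight $\mu$ with $\mu(A(x_0))>0$ such that the component $(\varphi(x)v)_\mu$ has nonzero Taylor series at $x_0$.

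Each $\mathfrak h_i$ then has a root with $\omega_\alpha(x_0)\ne0$. Otherwise $\operatorname{Ad}\varphi$ would be constant on $\mathfrak h_i$ near $x_0$, and (H2) would fail for $\operatorname{Ad}\varphi(x_0)^{-1}Z$ with $0\neq Z\in\mathfrak a\cap\mathfrak h_i$.

**Theorem 4.** *Let $H\subset\mathrm{SL}_d(\mathbb R)$, let $\Phi$ be expanding at $x_0$, and let $\Lambda\subset\mathbb R^d$ be any unimodular lattice. Then the set of $x$ with $\{\Phi_t(x)\Lambda\}_{t\ge0}$ bounded is HAW on a neighbourhood of $x_0$.*

The proof occupies this section. Implied constants may depend on $\Phi,\Lambda,\beta$ and Bob's first ball, but not on $t$, the levels $l$, or later moves.

### 3.1. Notation

By Mostow's theorem we may conjugate so that $H$ is stable under transposition. Let $V=\operatorname{End}(\mathbb R^d)$, with the conjugation action and the Hilbert–Schmidt norm. The lattice $V_{\mathbb Z}=\operatorname{End}(\Lambda)$ is self-dual for the invariant form $(Z,w)=\operatorname{tr}(Zw)$.

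Let $E=\bigwedge V$ and $E_{\mathbb Z}=\bigwedge V_{\mathbb Z}$. For $Z\in V$ and $v\in E$, let $Z\cdot v$ denote the Lie algebra action and $\iota_Zv$ the contraction with $(Z,\cdot)$. Both operations are equivariant, and $V_{\mathbb Z}\cdot E_{\mathbb Z}\subset E_{\mathbb Z}$.

Let $p_i$ be the orthogonal projection of $E$ whose kernel is the space of $H_i$-fixed vectors. Define $q_j$ likewise for $H_j\cdots H_r$, and put $q=q_1$ and $q_{r+1}=0$. These projections commute with each other and with $H$, and $1-q_j=\prod_{i\ge j}(1-p_i)$.

Since $\dim E<\infty$, (H2) gives $k_0\ge1$, $\varepsilon>0$ and a ball $U$ about $x_0$ such that
$$\max\big\{\|\partial^\gamma(\varphi v)_\mu(y)\|:\ |\gamma|\le k_0,\ \mu(A(y))\ge2\varepsilon\big\}\gg\|v\|\qquad(y\in U,\ v\in qE).\tag{4}$$
Shrinking $\varepsilon$ and $U$, we also arrange that on $\overline U$ each $\omega_\alpha$ is identically zero or nowhere zero, and that $\alpha(A)\ge2\varepsilon$ for all roots of $\mathfrak u$. The game is played on $U$.

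Let $\chi_i(x)$ be the maximum of $\alpha(A(x))$ over the roots of $\mathfrak h_i$ with $\omega_\alpha\ne0$. It is Lipschitz and at least $2\varepsilon$. Put $\sigma=\varepsilon/k_0$. Choose $k\ge k_0$ so that $k\sigma\ge\mu(A(y))$ for all $y\in U$ and all weights $\mu$ of $E$.

All polynomials below have degree bounded in terms of $k$ and $d$. This fixes $D$, and hence $J,\theta,\kappa$.

### 3.2. Polynomial models

Let $B(s)$ be the first $B_m$ of radius at most $e^{-s}$. For large $s$ its radius is $\asymp e^{-s}$. From now on $t$ is an integer with $t\ge t_0$, where $t_0$ is a large constant.

Let $x_t$ be the centre of $B(\sigma t)$, and let $Y_t$ be the Taylor polynomial of $Y$ of degree $k$ at $x_t$. Put
$$P_t(x)=e^{tA(x_t)}e^{Y_t(x)},\qquad s_i=t\chi_i(x_t),\qquad |v|_t=\|P_tv\|_{B(\sigma t)}.$$
Both $P_t$ and $P_t^{-1}$ are polynomial. Write $dP_t\,P_t^{-1}=\Omega_1+\dots+\Omega_r$, where $\Omega_i(x)$ is an $n$-tuple of elements of $\mathfrak h_i$. Operations on tuples are entrywise.

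**Lemma 5.**

(a) *On $B(\sigma t)$, the matrices $\Phi_tP_t^{-1}$ are uniformly bounded and $\|\Omega_i\|\asymp e^{s_i}$.*

(b) *$|v|_t\gg\|v\|$ for all $v\in E$.*

(c) *$|v|_{t'}\gg e^{\varepsilon(t'-t)}|v|_t$ for $t'\ge t$ and $v\in qE$.*

*Proof.* On $B(\sigma t)$ we have $t(A(x)-A(x_t))=O(1)$. Also $Y-Y_t$ and its first derivatives are $O(e^{-k\sigma t})$, while $e^{tA(x_t)}$ has norm $O(e^{k\sigma t})$ on $E$. Hence $\Phi_tP_t^{-1}=O(1)$ and $dP_t\,P_t^{-1}=\operatorname{Ad}(e^{tA(x_t)})\omega+O(1)$. This gives (a).

Let $v\in qE$, $y\in B(\sigma t')$ and $\tau\in\{t,t'\}$. By (a), $|v|_\tau\asymp\|e^{\tau A(y)}\varphi v\|_{B(\sigma\tau)}$. By Taylor expansion at $y$, this last norm differs by $O(\|v\|)$ from a quantity comparable to
$$\max_{\mu,\ |\gamma|\le k}\ e^{\tau(\mu(A(y))-\sigma|\gamma|)}\,\|\partial^\gamma(\varphi v)_\mu(y)\|.$$
Let $\Theta_\tau$ be the same maximum restricted to pairs with $\mu(A(y))-\sigma|\gamma|\ge\varepsilon$. By (4), $\Theta_\tau\gg e^{\varepsilon\tau}\|v\|$. So $\Theta_\tau$ bounds the omitted terms up to a constant and, for large $t_0$, absorbs the error. Thus $|v|_\tau\asymp\Theta_\tau$.

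This proves (c), and (b) for $v\in qE$. In general $|v|_t\ge\max(\|v-qv\|,|qv|_t)$, which gives (b). ∎

### 3.3. A gap principle

Call $t$ *$l$-critical* if some $v\in E_{\mathbb Z}$ satisfies $|v|_t\le e^l$ and $|qv|_t>e^{-l}$.

**Lemma 6.** *For $l\ge1$ there are $O(l)$ $l$-critical times.*

*Proof.* It suffices to exclude, for a large constant $C$, critical times $t_1<\dots<t_{\dim E+1}$ with gaps at least $Cl$. Let $v_i$ be corresponding vectors. By Lemma 5(b), $\|v_i\|\ll e^l$. Cramer's rule gives a nontrivial integer relation $\sum n_iv_i=0$ with $|n_i|\le e^{C_1l}$, where $C_1$ is independent of $C$. If $i$ is the least index with $n_i\ne0$, then Lemma 5(c) gives
$$e^{-l}<|qv_i|_{t_i}\le e^{C_1l}\sum_{j>i}|qv_j|_{t_i}\ll e^{(C_1+1-\varepsilon C)l}.$$
This is false for large $C$. ∎

Let $L(t)$ be the largest integer $l\in[1,\sigma t]$ for which $t$ is not $l$-critical, or $0$ if there is none. It is determined by $B(\sigma t)$. Whatever the course of play,
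$$\#\{t:L(t)\le l\}\ll l\qquad(l\ge1).\tag{5}$$

### 3.4. The strategy

There is $b=b(d)\geq 1$ such that the following holds for all large $T$ and all $g\in\mathrm{SL}_d(\mathbb R)$.

> $(\ast)$ If $\|gw\|\ge T^{-4}$ for all nonzero $w\in V_{\mathbb Z}$, then $g\Lambda=g'\Lambda$ for some $g'$ such that $g'$ and $g'^{-1}$ have norm at most $T^b$ on $E$.

Indeed, $gV_{\mathbb Z}=g\Lambda\otimes(g\Lambda)^*$, and $(g\Lambda)^*$ has a nonzero vector of length $O(1)$. So the nonzero vectors of $g\Lambda$ have length $\gg T^{-4}$. By Minkowski's second theorem, $g\Lambda$ has a basis of vectors of length $O(T^{4(d-1)})$.

Put
$$b_1=(b+4)d^2,\qquad b_2=b_1+3b+5,\qquad R=rb_2+2.$$
For each $t$, number the simple factors so that $s_1\le\dots\le s_r$, and use this numbering for $p_i$ and $q_j$. Put
$$\hat\Omega_i=e^{-s_i}(\Omega_1+\dots+\Omega_i),$$
which is bounded on $B(\sigma t)$.

Given a level $l$, put $T=e^l$ and $\delta_i=T^{-ib_2}$ for $0\le i\le r$. The *package* $(t,l)$ consists of the $r+1$ watches of level $l$ on
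$$\Psi_0w=T^2P_tw,\qquad\Psi_iw=T^{-b-4}\big(P_tw,\ \delta_i^{-1}(\hat\Omega_i,P_tw)\big)\in V\oplus\mathbb R^n\quad(1\le i\le r).$$

For each $t$ and each $1\le j\le r$, define
$$l_h=L(t)R^{-h}\quad(h\ge0),\qquad\tau_{j,0}=\sigma t,\qquad\tau_{j,h}=s_j-Rl_h\quad(h\ge1).$$
The $\tau_{j,h}$ are nondecreasing in $h$, since $s_j\ge2\sigma t$ and $L(t)\le\sigma t$.

Fix a large integer $l_*$. **For all $t$, $j$ and $h\ge1$ with $l_h\ge l_*$, Alice runs the package $(t,l_h)$ from the stage of $B(\tau_{j,h-1})$ to the stage of $B(\tau_{j,h})$.** She handles the requests by Lemma 2. All the data for time $t$ are known once $B(\sigma t)$ is reached.

We check the cost. At any stage $m$, only finitely many packages are running, and only $O(l)$ of them have level in $[l,l+1)$:

- For $h=1$, this follows from (5).
- For $h\ge2$, a running package satisfies $s_j=\log(1/\rho_m)+O(l)$. Fix $y\in B_m$. Then $s_j=t\chi(y)+O(1)$, where $\chi$ is one of the $r$ functions $\chi_i\ge2\varepsilon$. This leaves $O(l)$ values of $t$, and at most one $h$ for each $(t,j)$.

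So the cost at each stage is $O\big(\sum_{l\ge l_*}le^{-\theta l}\big)$. We take $l_*$ so large that this cost is at most $\theta/2$, that $(r+1)d^2e^{-\theta l_*}\le\theta/2$, and that $T\ge e^{l_*}$ exceeds the constants in the next proof.

### 3.5. Propagation of almost invariance

Fix $t$ and put $s_0=\sigma t$. For $s\ge s_0$ write
$$\|v\|_s=\|P_tv\|_{B(s)},\qquad\lambda(s)=\inf_{0\ne v\in E_{\mathbb Z}}\|v\|_s.$$
Let $I_j(s,l)$ be the statement:
$$\text{for all }v\in E_{\mathbb Z},\qquad\|v\|_s\le e^l\ \Longrightarrow\ \|q_jv\|_s\le e^{-l}.$$
It becomes weaker as $l$ decreases.

**Lemma 7.** *Let $l\ge l_*$ and $s_0\le s^*\le s\le s_j-Rl$. Suppose that the package $(t,l)$ is started at $B(s^*)$ and is still running at $B(s)$. If $I_j(s^*,Rl)$ holds and $\lambda(s^*)\ge e^{-l}$, then $I_j(s,l)$ holds.*

*Proof.* Let $v\in E_{\mathbb Z}$ with $\|v\|_s\le T$.

*Step 1: a test point.* Consider an auxiliary play which agrees with the actual one until $B(s)$ is reached. At that stage, make the additional request $(P_tq_jv,l)$. Afterwards run only the given package, forever, and let Bob play arbitrarily. The cost bound of Lemma 2 still holds.

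Let $x\in B(s)$ be the limit point of this play. Put $g=P_t(x)$, and evaluate $\Omega_i$ and $\hat\Omega_i$ at $x$. Let $W_i$ be the initial subspace of the watch on $\Psi_i$. By Lemmas 2 and 3,
$$\|q_jv\|_s\le T\|q_jgv\|,\qquad\|\Psi_i(x)w\|\ge T^{-2}\quad(w\in V_{\mathbb Z}\setminus W_i).\tag{6}$$

Since $\lambda(s^*)\ge T^{-1}$, we have $W_0=0$, so $(\ast)$ applies to $g$. Hence the nonzero vectors of $gE_{\mathbb Z}$ have norm $\gg T^{-b}$. Also, the dual lattice of $E_{\mathbb Z}$ has a basis $(f_a)$ such that
$$T^{-b}\|z\|\ll\max_a|f_a(g^{-1}z)|\ll T^b\|z\|\qquad(z\in E).$$
Define $w_a\in V$ by $(Z,w_a)=f_a(Z\cdot v)$ for all $Z\in V$. By self-duality, $w_a\in V_{\mathbb Z}$. By equivariance, $(Z,gw_a)=f_a(g^{-1}(Z\cdot gv))$. Therefore
$$T^{-b}\|Z\cdot gv\|\ll\max_a|(Z,gw_a)|\ll T^b\|Z\cdot gv\|\qquad(Z\in V).\tag{7}$$
In particular, $\|gw_a\|\ll T^{b+1}$.

*Step 2: from one direction to a whole factor.* We claim that for $j\le i\le r$,
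$$\|\hat\Omega_i\cdot gv\|\le\delta_i\quad\Longrightarrow\quad\|p_igv\|\ll\delta_{i-1}T^{-4}.\tag{8}$$
Assume the left side. By (7), $\|\Psi_i(x)w_a\|\ll T^{-3}$. So (6) shows that every $w_a$ lies in $W=W_i$.

Put $z=gv_W$ and $\nu=\dim W$. Two of the orthogonal components of $\Psi_iv_W$ are
$$T^{-(b+4)\nu}P_tv_W\qquad\text{and}\qquad\pm T^{-(b+4)\nu}\delta_i^{-1}\iota_{\hat\Omega_i}P_tv_W.$$
Since $W$ is small on $B(s^*)$, we get
$$\|v_W\|_{s^*}\le T^{b_1},\qquad\|\iota_{\hat\Omega_i}z\|\le\delta_iT^{b_1}.$$
Now $I_j(s^*,Rl)$ gives $\|p_iz\|\le\|q_jz\|\le T^{-R}\le\delta_i$.

The vector $z_0=z-p_iz$ is $H_i$-fixed. So $\phi(Z)=\iota_Zz_0$ defines an $H_i$-equivariant map $\mathfrak h\to E$, and $\|\phi(\hat\Omega_i)\|\ll\delta_iT^{b_1}$. Applying $p_i$ removes the contributions of the other factors, so $\|\phi(e^{-s_i}\Omega_i)\|\ll\delta_iT^{b_1}$.

Since $\mathfrak h_i$ is simple, every nonzero equivariant map $\mathfrak h_i\to E$ is injective. By compactness, the norms of its values at any two unit vectors are comparable, uniformly in the map. As $\|e^{-s_i}\Omega_i\|\asymp1$, it follows that
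$$\|\iota_Zz\|\ll\delta_iT^{b_1}\qquad\text{for all unit }Z\in\mathfrak h_i.$$

Because $w_a\in W$, we have $gw_a\wedge z=0$. Contracting gives $(Z,gw_a)z=gw_a\wedge\iota_Zz$. Since $\|z\|\gg T^{-b}$, this yields $|(Z,gw_a)|\ll\delta_iT^{b_1+2b+1}$. By (7),
$$\|Z\cdot gv\|\ll\delta_iT^{b_1+3b+1}=\delta_{i-1}T^{-4}\qquad\text{for all unit }Z\in\mathfrak h_i.$$
The common kernel of $\mathfrak h_i$ on $E$ is $\ker p_i$, so (8) follows.

*Step 3: descent through the factors.* We show that $\|q_igv\|\le\delta_{i-1}T^{-2}$ for $i=r+1,r,\dots,j$. This is trivial for $i=r+1$. Assume it for $i+1$, and put $v'=v-q_{i+1}v$.

The polynomial $P_tv'$ is bounded by $T$ on $B(s)$, and its derivative at $x$ is $e^{s_i}\hat\Omega_i\cdot gv'$. By (1),
$$\|\hat\Omega_i\cdot gv'\|\ll Te^{s-s_i}\le T^{1-R}\le\delta_iT^{-1}.$$
Since $\|gv-gv'\|\le\delta_iT^{-2}$, the hypothesis of (8) holds. Hence
$$\|q_igv\|\le\|q_{i+1}gv\|+\|p_igv\|\le\delta_{i-1}T^{-2}.$$

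Taking $i=j$ gives $\|q_jgv\|\le T^{-2}$. By (6), $\|q_jv\|_s\le T^{-1}$. ∎

### 3.6. End of the proof of Theorem 4

Let $1\le j\le r+1$. If $v$ is fixed by $H_j\cdots H_r$, then $\|d(P_tv)\|\ll e^{s_{j-1}}\|P_tv\|$ on $B(s_0)$. Therefore
$$q_jv=0\quad\Longrightarrow\quad\|P_tv\|\text{ varies by a bounded factor on }B(s_{j-1}).\tag{9}$$

We prove by induction on $j=0,\dots,r$ that there is $c_j\in(0,1)$ with $\lambda(s_j)\ge c_j$ for all but finitely many $t$. For $j=0$ this is Lemma 5(b). Let $j\geq1$, and consider those $t$ for which $\lambda(s_{j-1})\ge c_{j-1}$.

We first find a constant $l'\ge l_*$ such that
$$I_j(s',l')\text{ for all }s'\in[s_0,s]\quad\Longrightarrow\quad\lambda(s)\ge e^{-l'}.\tag{10}$$
Require $e^{-l'}\le\kappa c_{j-1}/2$, and suppose that $0\ne v\in E_{\mathbb Z}$ has $\|v\|_s<c_{j-1}$. The first ball on which the supremum of $\|P_tv\|$ falls below $c_{j-1}$ is $B(s')$ for some $s'\in(s_{j-1},s]$. By (2), $\|v\|_{s'}\ge\kappa c_{j-1}$. Then $I_j(s',l')$ gives $\|v-q_jv\|_{s'}\ge\kappa c_{j-1}/2$. By (9),
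$$\|v\|_s\ge\|v-q_jv\|_s\gg c_{j-1},$$
with a constant independent of $l'$. So (10) holds for large $l'$.

By (5), all but finitely many $t$ satisfy $L(t)\ge Rl'$. For such $t$, let $h_*\ge1$ be the last index with $l_{h_*}\ge l'$. We claim that for $0\le h\le h_*$,
$$I_j(s,l_h)\text{ holds for all }s\in[s_0,\tau_{j,h}].$$
For $h=0$ this holds because $t$ is not $L(t)$-critical. Suppose it holds for $h-1$. Then (10) gives $\lambda(\tau_{j,h-1})\ge e^{-l'}\ge e^{-l_h}$. Lemma 7, with $s^*=\tau_{j,h-1}$, now gives the claim for $h$.

By (10) again, $\lambda(\tau_{j,h_*})\ge e^{-l'}$. Since $s_j-\tau_{j,h_*}<R^2l'$, inequality (1) gives $\lambda(s_j)\ge c_j$ for a constant $c_j$. This completes the induction.

Finally, apply (9) with $j=r+1$. For all large $t$ we get $\|P_t(x_\infty)w\|\gg c_r$ for all nonzero $w\in V_{\mathbb Z}$. By $(\ast)$ with a fixed $T$, and by Lemma 5(a), the lattices $\Phi_t(x_\infty)\Lambda$ stay in a compact set for integer $t\geq0$. Hence they do so for all real $t\ge0$. ∎

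## 4. Arbitrary lattices in $G$

**Theorem 8.** *Let $H\subset G$ and let $\Phi$ be expanding at $x_0$. For every lattice $\Gamma\subset G$, the set of $x$ with $\{\Phi_t(x)\Gamma\}_{t\ge0}$ bounded in $G/\Gamma$ is HAW near $x_0$.*

*Proof.* A finite-index subgroup of $\Gamma$ is a product of irreducible lattices in factors of $G$. Conditions (H1) and (H2) pass to the projections of $H$. So we may assume that $\Gamma$ is irreducible and not cocompact, and that $H$ is nontrivial.

Suppose that $G$ has rank at least two. By Margulis's arithmeticity theorem for non-cocompact lattices, after passing to finite index $\operatorname{Ad}\Gamma$ preserves a lattice $\Lambda\subset\operatorname{Lie}G$ [Mo, Chapter 5]. The map $g\Gamma\mapsto\operatorname{Ad}(g)\Lambda$ is proper [R, Theorem 1.13]. So Theorem 4 applies.

Suppose that $G$ has rank one. We use the classical horoball argument, as in [AL]. After rescaling time, $A$ is constant. Choose $o$ so that $e^{tA}o$ is a geodesic, with endpoints $\xi^\pm$ as $t\to\pm\infty$. Let $\mathfrak n\supset\mathfrak u$ be the sum of the positive eigenspaces of $\operatorname{ad}A$ on $\operatorname{Lie}G$. The group $e^{\mathfrak n}$ fixes $\xi^+$, and $Z\mapsto e^Z\xi^-$ is a homeomorphism $\mathfrak n\to\partial X\setminus\{\xi^+\}$.

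We must bound the ray $c_x(t)=\Phi_t(x)^{-1}o$, which moves away from $\xi^+$ towards $\varphi(x)^{-1}\xi^-$. There is a $\Gamma$-invariant family of disjoint open horoballs with cocompact complement [GR]. Since $d\varphi\ne0$, the $x$ for which $c_x$ ends at one of their countably many base points form a thin set. We may disregard these $x$.

Let $\chi$ be the largest $\alpha(A)$ with $\omega_\alpha\ne0$. Choose $\zeta\in\mathfrak n^*$ with $\zeta\circ\operatorname{ad}A=\chi\zeta$ and $\zeta\circ\omega(x_0)\ne0$. Let $y_m$ be the centre of $B_m$, define $t_m$ by $e^{\chi t_m}\rho_m=1$, and put
$$Z_m(x)=\log\big(\Phi_{t_m}(x)\Phi_{t_m}(y_m)^{-1}\big)\in\mathfrak n.$$
The logarithmic derivative of $\Phi_{t_m}$ is $O(1/\rho_m)$, so $Z_m$ is bounded on $B_m$. On this ball $\zeta(Z_m)=F_m+O(\rho_m)$, where $F_m$ is affine with gradient of norm $\asymp1/\rho_m$.

The points $c_x(t)$ with $x\in B_m$ and $t\in[t_m,t_{m+1}]$ lie in an open ball of bounded radius. By disjointness and volume, only $O(1)$ horoballs meet this ball. For each of them not based at $\xi^+$, write the base point as $\Phi_{t_m}(y_m)^{-1}e^{-Z}\xi^-$ and request $(F_m-\zeta(Z),l)$, with $l$ a large constant. By Lemma 2, for all large $m$ and all these $Z$,
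$$\|Z_m(x_\infty)-Z\|\gg1.\tag{11}$$

Suppose that $c_{x_\infty}$ is unbounded. Then it enters horoballs at times $t'\to\infty$ and stays in them for longer and longer times. None of them is based at $\xi^+$. Let $t'\in[t_m,t_{m+1}]$, and translate by $\Phi_{t'}(x_\infty)$. We obtain horoballs with $o$ on their boundary, containing ever longer initial segments of the ray from $o$ to $\xi^-$. By negative curvature, their base points $e^{(t'-t_m)A}e^{Z_m(x_\infty)}e^{-Z}\xi^-$ tend to $\xi^-$. Hence $Z_m(x_\infty)-Z\to0$, contradicting (11). ∎

## 5. Proof of Theorem A

A convex function is bounded above on a ray exactly when it is nonincreasing there. So an analytic family fails to be free exactly when some Busemann function is bounded above on each ray of a nonempty open subfamily. In particular, freeness depends only on the asymptote classes of the rays.

Suppose that a family lies in a complete totally geodesic submanifold $X'\subset X$ and is free as a family in $X'$. Then $X'$ has no Euclidean factor. Indeed, a Euclidean coordinate and its negative are Busemann functions, and one of them would be nonincreasing on an open subfamily. So the transvections along $X'$ generate a connected semisimple subgroup of $G$ without compact factors.

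The next lemma uses the convexity argument of Kempf and Ness [KN] and a standard CAT(0) argument (compare [CM]). A similar alternative underlies P. Yang's equidistribution theorem for curves [Y2].

**Lemma 9.** *Let $X'$ be the symmetric space of $H$, with Cartan decomposition $\mathfrak h=\mathfrak k\oplus\mathfrak p$ at $o$ and $\mathfrak a\subset\mathfrak p$. Let $\Phi$ be analytic of the form (3), with each root of constant sign ($+$, $-$ or $0$) on $A(x)$. Suppose that the rays $c_x(t)=\Phi_t(x)^{-1}o$ form a free family in $X'$. Suppose also that some non-fixed vector $v$ in a finite-dimensional representation of $H$ satisfies $\sup_{t\ge0}\|\Phi_t(x)v\|<\infty$ for every $x$.*

*Then the $c_x$ are asymptotic to the rays of a free analytic family in a complete totally geodesic submanifold $X''\subsetneq X'$.*

*Proof.* Choose an inner product for which $\mathfrak k$ acts skew-symmetrically and $\mathfrak p$ symmetrically. Define $f(h^{-1}o)=\|hv\|^2$. Along each geodesic, $f$ is a positive combination of real exponentials, so it is convex. Also $\log f$ is Lipschitz. Hence $f$ is nonincreasing on every ray asymptotic to some $c_x$.

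Suppose that $f$ has no minimum. Then the closed convex sets $C_k=\{f\le\inf f+1/k\}$ leave every compact set. Along a subsequence, the projections of $o$ to $C_k$ converge to some $\eta\in\partial X'$. Projections are $1$-Lipschitz, so the projections $y_k$ of any other point $y$ also converge to $\eta$.

Let $\xi=c_x(\infty)$. The ray from $y_k$ to $\xi$ lies in $C_k$, so $\angle_{y_k}(y,\xi)\ge\pi/2$. By nonpositive curvature, $\angle_y(y_k,\xi)\le\pi/2$. In the limit, $\angle_y(\eta,\xi)\le\pi/2$ for all $y$. Thus the Busemann function of $\eta$ is nonincreasing on every $c_x$, contradicting freeness.

So $f$ has a minimum, say at $o'=h^{-1}o$. The exponential formula shows that the set of minima is
$$X''=\{h^{-1}e^Zo:\ Z\in\mathfrak p,\ Z\cdot hv=0\}.$$
These $Z$ form a Lie triple system, so $X''$ is complete and totally geodesic. It is proper because $\mathfrak p$ generates $\mathfrak h$ and $v$ is not fixed. The ray $c'_x$ from $o'$ asymptotic to $c_x$ lies in $X''$.

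By the Iwasawa decomposition, we can write $\varphi(x)h^{-1}=p(x)k(x)$ analytically, with $k(x)o=o$ and $e^{tA(x)}p(x)e^{-tA(x)}$ bounded for $t\ge0$. Then
$$c'_x(t)=\big(e^{tA(x)}k(x)h\big)^{-1}o,\tag{12}$$
so the new family is analytic. It is free in $X''$ because the Busemann functions of $X''$ are restrictions of those of $X'$. ∎

Theorem A is the case $X'=X$ of the following.

**Proposition 10.** *Suppose that an analytic family lies in a complete totally geodesic submanifold $X'\subset X$ and is free in $X'$. Then for every lattice $\Gamma\subset G$ its bounded rays form a HAW set.*

*Proof.* We induct on $\dim X'$. There are no free families when $\dim X'\le1$. Let $H$ be the transvection group of $X'$, and let $\mathfrak h=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition at $o\in X'$. Write $c_x(t)=h(x)e^{-tZ(x)}o$, with $h(x)\in H$ and $Z(x)\in\mathfrak p$ analytic. By Lemma 1, we may work locally and discard thin sets.

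*Normal form.* Outside a thin set, the rank of $\operatorname{ad}Z(x)$ is locally constant. Let $x_1$ be such a point, and choose a Cartan subspace $\mathfrak a\subset\mathfrak p$ containing $A_1=Z(x_1)$. We have $\mathfrak p=[\mathfrak k,A_1]\oplus(\mathfrak p\cap\ker\operatorname{ad}A_1)$. So the implicit function theorem gives, near $x_1$, an analytic decomposition
$$Z(x)=\operatorname{Ad}(k(x))A(x),\qquad k(x)o=o,\quad A(x)\in\mathfrak p\cap\ker\operatorname{ad}A_1,\quad A(x_1)=A_1.$$
The operator $\operatorname{ad}A(x)$ preserves the image and the kernel of $\operatorname{ad}A_1$, and it is invertible on the image. By constancy of rank it vanishes on the kernel, which contains $\mathfrak a$. Hence $A(x)\in\mathfrak a$, and each root has constant sign on $A(x)$ near $x_1$.

Thus $c_x(t)=(e^{tA(x)}g(x))^{-1}o$ with $g$ analytic. Write $\mathfrak h=\mathfrak q\oplus\mathfrak u$, where $\mathfrak q$ is the sum of the nonpositive eigenspaces of $\operatorname{ad}A_1$. Near $x_1$ there is an analytic factorization
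$$g(x)=e^{Q(x)}e^{Y(x)}g(x_1),\qquad Q(x)\in\mathfrak q,\quad Y(x)\in\mathfrak u.\tag{13}$$
Here $\operatorname{Ad}(e^{tA(x)})Q(x)$ is bounded for $t\ge0$. After passing to asymptotic rays, translating by $g(x_1)$ and conjugating $\Gamma$, we may therefore assume that $c_x(t)=\Phi_t(x)^{-1}o$ on a ball, with $\Phi$ analytic of the form (3). The ray $c_x$ is bounded exactly when $\{\Phi_t(x)\Gamma\}_{t\ge0}$ is.

*The alternative.* Consider the analytic maps $\omega_\alpha$ and $\mu\circ A$, where $\mu$ runs through the countably many weights of representations of $H$. Discard the zeros of those which do not vanish identically. Let $x_0$ be a remaining point. Then (H1) holds at $x_0$. If (H2) also holds, Theorem 8 gives the HAW property near $x_0$.

Otherwise, by analyticity, there is a non-fixed $v$ with $(\varphi v)_\mu\equiv0$ whenever $\mu(A(x_0))>0$. The other weights of its representation satisfy $\mu(A(x))\le0$ near $x_0$. So $\Phi_t(x)v$ is bounded in $t\geq 0$ for all $x$ near $x_0$. Lemma 9 and the induction hypothesis now give the HAW property near $x_0$. ∎

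## 6. The remaining results

**Proof of Corollary B.** Fix $\eta\in\partial X$ and a closed Weyl chamber at infinity containing it. Consider the regular directions at $o$ whose chamber is opposite to this one. By the Bruhat decomposition they form an open dense semialgebraic subset of $S_oX$. Its complement therefore lies in a proper algebraic subset of the sphere.

A ray with such a direction is asymptotic to a ray in a flat containing both chambers. Let $\xi$ be its direction in this flat. Then $-\xi$ lies in an open chamber whose closure contains $\eta$, so $\langle\eta,-\xi\rangle>0$. Hence the Busemann function of $\eta$ tends to $+\infty$ along the ray.

So an open subset of $N$ whose rays lie in a horoball is contained in a proper algebraic subset. By analyticity and connectedness, the same would hold for $N$. Thus the family is free, and Theorem A applies. ∎

**Proof of Corollary C.** (1) On $\mathrm{SL}_d(\mathbb R)/\mathrm{SO}(d)$, every Busemann function has the form
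$$g^{-1}o\longmapsto\sum_{0<k<d}a_k\log\|g(e_1\wedge\dots\wedge e_k)\|+\text{const},$$
where $(e_i)$ is some basis and the $a_k\ge0$ are not all zero. The condition $\|g_t\psi(x)v\|\to\infty$ says that the expanding component of $\psi(x)v$ is nonzero. By analyticity, it holds on an open dense set for each $v$ in the hypothesis. So the family $(g_t\psi(x))^{-1}o$, rescaled to unit speed, is free. Theorem A applies.

(2) Let $0\ne v\in\bigwedge^k\mathbb R^{a+m}$ with $0<k<a+m$. The coordinates of $u_Fv$ are linear combinations of $1$ and the minors of $F$. If the expanding component of $u_{F(x)}v$ vanished for all $x$, that of $u_Fv$ would vanish for every matrix $F$. But the span of the vectors $u_Fv$ contains a nonzero vector fixed by the unipotent group $\{u_F\}$. Such vectors lie in $\bigwedge^k\mathbb R^a$ if $k\le a$, and in $\bigwedge^a\mathbb R^a\otimes\bigwedge^{k-a}\mathbb R^m$ if $k\geq a$. Both spaces are expanded by $g_t$, a contradiction. So (1) applies. ∎

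**Proof of Theorem D.** Take $H=\mathrm{SL}_{m+1}(\mathbb R)$, $A=\operatorname{diag}(1,-w_1,\dots,-w_m)$ and $\varphi=u_f$. The nonzero root components of $\omega$ are the $df_j$. By nondegeneracy their zeros have finite order, so (H1) holds outside a thin set. By Theorem 4 and Lemma 1, it remains to prove (H2) at each $x_0$.

Suppose that (H2) fails for a non-fixed $v$. Then the Taylor series of $f$ at $x_0$ solves the polynomial equations in $y$ which say that $u_yv$ has no expanding component. Artin's approximation theorem [Ar] states that a formal solution of analytic equations agrees, to any prescribed order, with a convergent solution. So there is an analytic solution $f^*$ near $x_0$ which is still nondegenerate at $x_0$.

The functions $1,f_1^*,\dots,f_m^*$ are linearly independent. By the proof of Corollary C, the corresponding rays form a free family. Lemma 9 moves them to a free family in a proper totally geodesic submanifold. Its transvection algebra $\mathfrak l$ is a proper semisimple subalgebra of $\mathfrak{sl}_{m+1}(\mathbb R)$. By (12), $\mathfrak l$ contains a conjugate of $A$. We show that this is impossible.

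After conjugation, $A$ lies in a Cartan subspace $\mathfrak a$ of $\mathfrak l$ consisting of diagonal matrices, with positions indexed $0,\dots,m$. The images of $A$ under the Weyl group of $\mathfrak l$ sum to zero, and each has one positive and $m$ negative diagonal entries. So for each $j$, one of them, $A_j$, has its positive entry in position $j$. As each $A_j$ has trace zero, the entries of $A_1,\dots,A_m$ in positions $1,\dots,m$ form a strictly diagonally dominant matrix. Hence $\dim\mathfrak a=m$.

It follows that $\mathfrak l$ is spanned by all traceless diagonal matrices and the elementary matrices $E_{jk}$ with $j\neq k$ and $j\sim k$, for some equivalence relation $\sim$. Since $\mathfrak l$ has no centre, there is only one class. So $\mathfrak l=\mathfrak{sl}_{m+1}(\mathbb R)$, a contradiction. ∎

**Proof of Theorem E.** We may assume that $L$ is connected. We use the standard reduction in [GW, proof of Theorem 1.5]: $L/\Delta$ fibres with compact fibres over $G/\Gamma$, where $G$ is a centre-free semisimple quotient of $L$ without compact factors and $\Gamma$ is a lattice. If $G$ is trivial there is nothing to prove.

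Let $x$ run over the unit sphere of $\operatorname{Lie}L$, and let $Z(x)$ be its image in $\operatorname{Lie}G$. Outside a thin set, $Z(x)$ is regular semisimple. Locally we can then write, analytically,
$$Z(x)=\operatorname{Ad}(g(x)^{-1})\big(A(x)+C(x)\big),$$
where $A(x)$ and $C(x)$ lie in the split and compact parts of a fixed Cartan subalgebra $\mathfrak c$. For boundedness, $e^{tZ(x)}$ can be replaced by $e^{tA(x)}g(x)$.

Outside a further thin set, the restricted roots have locally constant signs on $A(x)$. Let $H$ be the product of the simple factors in which $A(x)$ is nonzero. Applying (13) in $G$ and conjugating $\Gamma$, we reduce to an analytic family $\Phi_t(x)\Gamma$ with $\Phi_t(x)\in H$ of the form (3). Condition (H1) holds outside a thin set.

The positive multiples of the $Z(x)$ fill an open set. So the cosets $e^{\mathfrak c}g(x)$ fill an open set. Since $\mathfrak c\subset\mathfrak q$, the image of $\varphi$ contains an open subset of $e^{\mathfrak u}$.

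Suppose that (H2) fails at $x_0$ for $v$. By analyticity, $\varphi(x)v$ lies in the sum of the nonpositive eigenspaces of $A(x_0)$ for all $x$. This sum is preserved by $\mathfrak q\cap\mathfrak h$. So it contains $hv$ for an open set of $h\in H$, and hence for all $h\in H$. On the span of $Hv$, the element $A(x_0)$ has trace zero and no positive eigenvalue, so it acts trivially. It generates $\mathfrak h$ as an ideal, so $v$ is fixed, a contradiction. Theorem 8 and Lemma 1 finish the proof. ∎

## References

[ABV] J. An, V. Beresnevich, S. Velani, *Badly approximable points on planar curves and winning*, Adv. Math. 324 (2018).

[AL] C. S. Aravinda, E. Leuzinger, *Bounded geodesics in rank-1 locally symmetric spaces*, Ergodic Theory Dynam. Systems 15 (1995).

[Ar] M. Artin, *On the solutions of analytic equations*, Invent. Math. 5 (1968).

[BFKRW] R. Broderick, L. Fishman, D. Kleinbock, A. Reich, B. Weiss, *The set of badly approximable vectors is strongly $C^1$ incompressible*, Math. Proc. Cambridge Philos. Soc. 153 (2012).

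[BNY1] V. Beresnevich, E. Nesharim, L. Yang, *Bad(w) is hyperplane absolute winning*, Geom. Funct. Anal. 31 (2021).

[BNY2] V. Beresnevich, E. Nesharim, L. Yang, *Winning property of badly approximable points on curves*, Duke Math. J. 171 (2022).

[CM] P.-E. Caprace, N. Monod, *Isometry groups of non-positively curved spaces: structure theory*, J. Topol. 2 (2009).

[DS] S. Datta, L. Shao, *Hyperplane winning for bad in manifolds*, arXiv:2610.12037.

[EGL] M. Einsiedler, A. Ghosh, B. Lytle, *Badly approximable vectors, $C^1$ curves and number fields*, Ergodic Theory Dynam. Systems 36 (2016).

[FKMS] L. Fishman, D. Kleinbock, K. Merrill, D. Simmons, *Intrinsic Diophantine approximation on manifolds: general theory*, arXiv:1509.05439.

[FSU] L. Fishman, D. Simmons, M. Urbański, *Diophantine approximation and the geometry of limit sets in Gromov hyperbolic metric spaces*, Mem. Amer. Math. Soc. 254 (2018).

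[GR] H. Garland, M. S. Raghunathan, *Fundamental domains for lattices in (R-)rank 1 semisimple Lie groups*, Ann. of Math. 92 (1970).

[GW] L. Guan, C. Wu, *Bounded geodesics on locally symmetric spaces*, arXiv:2503.14007.

[Kh] O. Khalil, *Bounded and divergent trajectories and expanding curves on homogeneous spaces*, arXiv:1806.06832.

[Kl] D. Kleinbock, *Flows on homogeneous spaces and Diophantine properties of matrices*, Duke Math. J. 95 (1998).

[KM] D. Kleinbock, G. Margulis, *Flows on homogeneous spaces and Diophantine approximation on manifolds*, Ann. of Math. 148 (1998).

[KN] G. Kempf, L. Ness, *The length of vectors in representation spaces*, Lecture Notes in Math. 732 (1979).

[KW] D. Kleinbock, B. Weiss, *Values of binary quadratic forms at integer points and Schmidt games*, Contemp. Math. 631 (2015).

[LMMS] E. Lindenstrauss, G. Margulis, A. Mohammadi, N. Shah, *Quantitative behavior of unipotent flows and an effective avoidance principle*, J. Anal. Math. (2024).

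[Mo] D. W. Morris, *Introduction to Arithmetic Groups*, Deductive Press, 2015.

[R] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[W1] C. Wu, *Bad(r;s) is hyperplane absolute winning*, arXiv:2609.22016.

[W2] C. Wu, *Bounded orbits on homogeneous spaces and bounded geodesics on locally symmetric spaces*, arXiv:2610.24979.

[Y1] L. Yang, *Badly approximable points on manifolds and unipotent orbits in homogeneous spaces*, Geom. Funct. Anal. 29 (2019).

[Y2] P. Yang, *Equidistribution of expanding translates of curves and Diophantine approximation on matrices*, arXiv:1809.08515.

[Z] Z. C. Zhao, *Non-degeneracy and fibering with applications to Diophantine approximation*, arXiv:2610.10799.
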